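\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Non-solvable Galois subfields of division algebras over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schacher's conjecture predicts that every finite group with metacyclic Sylow subgroups is the Galois group of a maximal subfield of a division algebra with center $\Q$. It is known for solvable groups and for a few small simple groups.

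We prove it for $\PSL_2(q)$ and $\PGL_2(q)$ whenever $q$ is an odd prime or the square of one and $q\not\equiv\pm1\pmod{32}$. The conjecture follows for all simple groups of order not divisible by $32$, and for all groups with dihedral $2$-Sylow subgroups of order at most $16$. In particular, at least seven eighths of the non-abelian finite simple groups, counted by order, are $\Q$-admissible. The proof also gives new regular realizations of $\PSL_2(p)$ over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. A finite extension $L/K$ is {\it adequate} if $L$ is a maximal subfield of a division algebra with center $K$. A finite group $G$ is {\it $K$-admissible} if some adequate extension of $K$ is Galois with group $G$, that is, if some division algebra with center $K$ is a $G$-crossed product. Schacher \cite{Sch} showed that a $\Q$-admissible group is {\it Sylow-metacyclic}, meaning that all of its Sylow subgroups are metacyclic. The main open problem of the subject is the converse (see \cite[Problem 11.2]{ABGV}):

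\begin{conj}\label{main.conj}
All Sylow-metacyclic groups are $\Q$-admissible.
\end{conj}

Sonn \cite{So} proved the conjecture for solvable groups. The non-abelian simple groups to which it applies are $A_7$, $M_{11}$ and the groups $\PSL_2(p)$, $\PSL_2(p^2)$ with $p$ an odd prime \cite{CS}. They have been treated one at a time: $A_5$ in \cite{GS}, $A_6$ and $A_7$ in \cite{FV,SS}, $\PSL_2(7)$ and $\PSL_2(11)$ in \cite{AS}, and $M_{11}$ in \cite{KN}. Further small cases can be read off from explicit polynomials, such as $\PSL_2(13)$ from \cite{Kar}. We know of no infinite family of non-abelian simple groups for which the conjecture appears in the literature.

Zywina \cite{Zy} realized every $\PSL_2(p)$ as a Galois group over $\Q$. Admissibility asks for more: the dihedral $2$-Sylow subgroup must lie in the decomposition groups of two different primes. We prove:

\begin{thm}\label{PSL.thm}
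Let $p$ be an odd prime and let $q\in\{p,p^2\}$ satisfy $q>3$ and $q\not\equiv\pm1\pmod{32}$. Then $\PSL_2(q)$ and $\PGL_2(q)$ are $\Q$-admissible.
\end{thm}

\begin{cor}\label{simple.cor}
Conjecture \ref{main.conj} holds for every simple group whose order is not divisible by $32$. Among the non-abelian simple groups of order at most $x$, the proportion of $\Q$-admissible ones is at least $7/8-o(1)$ as $x\to\infty$.
\end{cor}

Over other number fields the metacyclic condition has to be refined. Write $\sigma_{t,n}$ for the automorphism of $\Q(\mu_n)$ that raises $\mu_n$ to the power $t$. We say that $G$ satisfies {\it Liedahl's condition over $K$} (cf. \cite{Li}) if each of its Sylow subgroups has a presentation
\begin{equation}\label{pres.equ}
\langle x,y\mid x^m=y^i,\ y^n=1,\ x^{-1}yx=y^t\rangle
\end{equation}
in which $\sigma_{t,n}$ fixes $K\cap\Q(\mu_n)$. Neftin showed that this condition is necessary for the existence of a tamely ramified adequate $G$-extension of $K$, and sufficient if $G$ is solvable \cite[Theorem 1.3]{Nef}. He asked whether it implies $K$-admissibility for every $G$ \cite[Question 1.2]{Nef}. We answer this for the following groups, where the Klein four-group counts as dihedral.

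\begin{thm}\label{main.thm}
Let $K$ be a number field such that $K\cap\Q(\mu_{16})$ is real. Let $G$ be a finite group whose $2$-Sylow subgroups are dihedral of order at most $16$. If $G$ satisfies Liedahl's condition over $K$, then $G$ is $K$-admissible. In particular, Conjecture \ref{main.conj} holds for $G$.
\end{thm}

The key step is Theorem \ref{cover.thm}. It provides a surface $X$ over $\Q$ with an action of $\PGL_2(q)$, such that the quotients by $\PGL_2(q)$ and by $\PSL_2(q)$ are both rational over $\Q$, and such that special points of $X$ supply the required decomposition groups. In particular, $\PSL_2(p)$ is a regular Galois group over $\Q$ for all $p\not\equiv\pm1\pmod{32}$. The theorems of Shih \cite{Sh} and Malle (see \cite{Cl}) give this when one of $2,3,5,7$ is a non-residue modulo $p$, and so omit a set of primes of density $1/16$. The omitted set now has density $1/64$.

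The construction starts from a known rank two local system on the line minus four points, attached to an elliptic curve and a character of order $N$ of its fundamental group. It is a middle convolution in the sense of Katz \cite{Ka}, and we follow its description by Lam and Litt \cite{LL}. It is closely related to Mestre's curves with real multiplication \cite{Me}. Real multiplication has long been used to realize the groups $\PSL_2(p^2)$; see \cite{Me,DW,DG}. The passage from $\PGL_2$ to $\PSL_2$ by a quadratic twist is Shih's idea, and the use of branch points to create decomposition groups is standard (cf. \cite{KN}).

What we add is a twist of the line by the $2$-torsion of the elliptic curve. After this twist only the {\it square} of the character has to be rational, so the family lives over $X_1(N/2)$ rather than $X_1(N)$. Moreover, it acquires an inertia group of order $N$ which is not contained in $\PSL_2(q)$. The price is that the line becomes a non-split conic, and we have to prove that the resulting conic bundles are rational.

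We do not prove Conjecture \ref{main.conj} in full. The case $q\equiv\pm1\pmod{32}$ is beyond this construction, since $X_1(16)$ has no non-cuspidal rational points. We also prove nothing new about groups with semidihedral or quaternion $2$-Sylow subgroups. The latter include $\SL_2(p)$, for which even the inverse Galois problem is open (see \cite{Kar}). Finally, we do not claim that our extensions are tame at every prime.

\section{Specializations and embedding problems}\label{prelim.sec}

We write $G_k$ for the absolute Galois group of a field $k$ and $\cyc$ for the cyclotomic character. A {\it $G$-extension} is a Galois extension with group $G$. Finite groups act on varieties from the right.

\subsection{Specializations with prescribed local behavior}

Adequacy is checked by Schacher's criterion \cite[Proposition 2.6]{Sch}: a $G$-extension $L/K$ is adequate if and only if, for each prime $r$, at least two primes of $K$ have local degree divisible by the order of an $r$-Sylow subgroup of $G$. The following form of the usual twisting argument produces such primes.

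\begin{lem}\label{spec.lem}
Let $X$ be a smooth geometrically irreducible $\Q$-variety with a faithful action of a finite group $G$, such that $\Q(X)^G$ is purely transcendental over $\Q$. For each $\ell$ in a finite set $\Sigma$ of primes, let $\varphi_\ell:G_{\Q_\ell}\to G$ be a homomorphism for which some $x_\ell\in X(\overline{\Q}_\ell)$ satisfies
\begin{equation}\label{twist.equ}
\sigma(x_\ell)=x_\ell\,\varphi_\ell(\sigma)\qquad\text{for all }\sigma\in G_{\Q_\ell}.
\end{equation}
Then for every number field $M$ there is a $G$-extension $L/\Q$, linearly disjoint from $M$, which induces $\varphi_\ell$ up to conjugacy at each $\ell\in\Sigma$.
\end{lem}

\begin{proof}
Some dense open $X^\circ\subseteq X$ is a $G$-torsor over an open subset $W$ of an affine space. By (\ref{twist.equ}), the twist of $X$ by $\varphi_\ell$ has a $\Q_\ell$-point. Since the twist is smooth and irreducible, its $\Q_\ell$-points are Zariski dense, so we may assume $x_\ell\in X^\circ$. The fiber over the image $w_\ell\in W(\Q_\ell)$ of $x_\ell$ is then the torsor defined by $\varphi_\ell$. By Krasner's lemma the same holds at all points close to $w_\ell$. Hilbert's irreducibility theorem is compatible with weak approximation \cite[Chapter 3]{Se}. Hence some $w\in W(\Q)$ is close to every $w_\ell$ and has a fiber which is irreducible over $M$. This fiber defines $L$.
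\end{proof}

\subsection{Embedding problems with kernel of odd order}

We need a special case of Neukirch's main theorem in \cite{Neu}.

\begin{thm}[Neukirch]\label{Neu.thm}
Let $k/\Q$ be a $C$-extension and let $R=O\rtimes C$, where $|O|$ is prime to the number of roots of unity in $k$. Let $\Sigma$ be a finite set of primes which split completely in $k$, and let $\varphi_\ell:G_{\Q_\ell}\to O$, $\ell\in\Sigma$, be homomorphisms. Then $k$ is the fixed field of $O$ in an $R$-extension of $\Q$ which induces each $\varphi_\ell$ up to conjugacy.
\end{thm}

The relevant embedding problems come from the following description, which is close to the results of \cite{CS}.

\begin{lem}\label{group.lem}
Let $G$ be a non-solvable Sylow-metacyclic group with dihedral $2$-Sylow subgroups. Let $O$ be its largest normal subgroup of odd order, and put $\overline G=G/O$.
\begin{enumerate}
\item $\overline G$ is $A_7$, $\PSL_2(q)$ or $\PGL_2(q)$, where $q>3$ is an odd prime or the square of one.
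\item Some $H\lhd G$ maps isomorphically onto the socle of $\overline G$. With $C=\overline G/H$ and $R=G/H$ one has $R\cong O\rtimes C$ and $G\cong\overline G\times_C R$.
\end{enumerate}
\end{lem}

\begin{proof}
By Gorenstein and Walter \cite{GW}, either $\overline G\cong A_7$, or $\overline G$ is a subgroup of ${\rm P\Gamma L}_2(q)$, $q=p^f>3$ odd, which contains $\PSL_2(q)$ or $\PGL_2(q)$ with odd index. Since $(\Z/p)^f$ must be metacyclic, $f\le 2$. This gives (1).

Let $H$ be the last term of the derived series of $G$. It is perfect and maps onto the socle of $\overline G$. A chief factor of $G$ below $O$ has the form $(\Z/r)^j$ with $r$ odd and $j\le2$, so $H$ acts on it through a perfect subgroup of $\SL_j(r)$. A $2$-Sylow subgroup of this subgroup is a section of a dihedral group and has at most one involution, hence is cyclic. By the theorems of Burnside and Feit--Thompson the action is trivial.

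Thus $H$ stabilizes a normal series of $O$ and, being perfect, centralizes $O$. So $H$ is quasisimple with center $H\cap O$ of odd order. If this center were non-trivial, $H$ would be the triple cover of $A_6$ or $A_7$. Its $3$-Sylow subgroups would have order $27$ and exponent $3$, and would not be metacyclic. Hence $H\cap O=1$. Since $|C|\le 2$, (2) follows.
\end{proof}

\subsection{Conic bundles}\label{conic.sec}

We recall two classical facts. Let $\beta\in\Br(\Q(t))$ be the class of a conic. At each closed point $v$ of $\PP^1$ it has a residue in $\Q(v)^\times/\Q(v)^{\times2}$.

\begin{enumerate}
\item[(B1)] The product of the norms to $\Q$ of the residues is a square. If all residues are trivial, then $\beta\in\Br(\Q)$. (Faddeev; see \cite[\S6.4]{GSz}.)
\item[(B2)] Suppose that the points with non-trivial residue have total degree at most $3$. Then the associated smooth projective conic bundle surface satisfies the Hasse principle, and it is $\Q$-rational if it has a $\Q$-point. (See \cite{Is} and the introduction of \cite{BMS}.)
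\end{enumerate}

\section{Non-solvable Galois groups of adequate extensions}

\subsection{Proofs of Theorems \ref{PSL.thm} and \ref{main.thm}}

Let $q$ be as in Theorem \ref{PSL.thm}, and put $\Gamma=\PGL_2(q)$ and $\Gamma_0=\PSL_2(q)$. Let $N$ be the largest power of $2$ such that $q\equiv\pm1\pmod N$. Then $N\in\{4,8,16\}$, and the $2$-Sylow subgroups of $\Gamma$ and $\Gamma_0$ are dihedral of orders $2N$ and $N$. Let $F$ be the maximal real subfield of $\Q(\mu_N)$.

\begin{thm}\label{cover.thm}
There is a smooth projective geometrically irreducible surface $X$ over $\Q$ with a faithful action of $\Gamma$ such that:
\begin{enumerate}
\item[\rm(a)] $X/\Gamma$ and $X/\Gamma_0$ are rational over $\Q$;
\item[\rm(b)] there are $x_0\in X(\overline\Q)$, an element $g\in\Gamma$ of order $N$ and a continuous homomorphism $h:G_F\to\Gamma$ such that for all $\sigma\in G_F$,
$$x_0g=x_0,\qquad \sigma(x_0)=x_0h(\sigma),\qquad h(\sigma)\,g\,h(\sigma)^{-1}=g^{\cyc(\sigma)};$$
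\item[\rm(c)] a $p$-Sylow subgroup of $\Gamma$ fixes a point $x_1\in X(\overline\Q)$.
\end{enumerate}
\end{thm}

We prove Theorem \ref{cover.thm} in Section \ref{cover.sec}, and first derive the results of the introduction from it. The next proposition contains Theorem \ref{PSL.thm}.

\begin{prop}\label{adequate.prop}
Let $\overline G$ be $\Gamma$ or $\Gamma_0$. Let $K\subseteq M$ be number fields with $K\cap\Q(\mu_{16})$ real. Then there is a $\overline G$-extension $L/\Q$, linearly disjoint from $M$, such that $LK/K$ is adequate.
\end{prop}

\begin{proof}
The automorphism $\sigma_{-1,16}$ extends to an automorphism of $K(\mu_{16})$ over $K$. By Chebotarev's theorem there are infinitely many primes $\ell\equiv-1\pmod{16}$ for which $K$ embeds in $\Q_\ell$. Choose two of them at which $h$ is unramified. For such $\ell$ we have $F\subseteq\Q_\ell$. The image $f$ under $h$ of a Frobenius element at $\ell$ satisfies $fgf^{-1}=g^{\ell}=g^{-1}$.

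The tame quotient of $G_{\Q_\ell}$ is generated by a Frobenius element $\phi$ and an inertia element $\tau$, subject to $\phi\tau\phi^{-1}=\tau^\ell$. If $\overline G=\Gamma$, define $\varphi_\ell$ by $\tau\mapsto g$ and $\phi\mapsto f$. If $\overline G=\Gamma_0$, note that $g\notin\Gamma_0$, since $\Gamma_0$ has no element of order $N$. In this case let $\tau\mapsto g^2$, and send $\phi$ to whichever of $f$ and $gf$ lies in $\Gamma_0$. In both cases (\ref{twist.equ}) holds for $x_0$, by (b). The element $\varphi_\ell(\tau)$ centralizes $g$, whereas $\varphi_\ell(\phi)$ inverts $g$, and $g\ne g^{-1}$. So the order of the image of $\varphi_\ell$ is divisible by twice the order of $\varphi_\ell(\tau)$, that is, by $2N$ for $\Gamma$ and by $N$ for $\Gamma_0$.

Next choose two further primes $\ell$ which split completely in $K(\mu_p)$ and in a field of definition of $x_1$. The $p$-Sylow subgroup in (c) is $\Z/p$ or $(\Z/p)^2$, so there is a homomorphism $\varphi_\ell$ from $G_{\Q_\ell}$ onto it. It satisfies (\ref{twist.equ}) for $x_1$.

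Apply Lemma \ref{spec.lem} to these four primes. Then $LK/K$ is a $\overline G$-extension. Since $K$ embeds in each of the four fields $\Q_\ell$, Schacher's criterion holds for $r=2$ and $r=p$. All other Sylow subgroups of $\overline G$ are cyclic, and for them the criterion follows from Chebotarev's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
For solvable $G$ this is \cite[Theorem 1.3]{Nef}. Assume that $G$ is not solvable and use the notation of Lemma \ref{group.lem}. Let $\nu$ be a common multiple of $|G|$ and of the parameters $n$ in the given presentations (\ref{pres.equ}).

We claim that there is an adequate $\overline G$-extension $L/K$, linearly disjoint from $K(\mu_\nu)$, such that $L^H=Kk$ for a $C$-extension $k/\Q$ with $k\cap\Q(\mu_\nu)=\Q$. If $\overline G$ is $\PSL_2(q)$ or $\PGL_2(q)$, the bound on the $2$-Sylow subgroups gives $q\not\equiv\pm1\pmod{32}$, and Proposition \ref{adequate.prop} applies with $M=K(\mu_\nu)$. The group $A_7$ is admissible over every number field not containing $\sqrt{-1}$ \cite{SS}. In that case $k=\Q$, and disjointness holds because $A_7$ is simple. This proves the claim.

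Let $r$ be a prime dividing $|O|$. An $r$-Sylow subgroup of $G$ has the form $H_r\times O_r$ with $H_r\le H$ and $O_r\le O$. We choose $\tau_r\in\Gal(L(\mu_\nu)/K)$ as follows.
\begin{itemize}
\item If $H_r=1$, take the given presentation (\ref{pres.equ}) of $O_r$. Let $\tau_r$ be trivial on $L$ and equal to $\sigma_{t,n}$ on $\Q(\mu_n)$.
\item If $H_r\neq1$, then $H_r$ and $O_r$ are cyclic, because their product is generated by two elements. Let $\tau_r$ be a generator of $H_r$ on $L$ and trivial on $\mu_\nu$.
\end{itemize}
For each $r$ choose two primes $\mathfrak l$ of $K$ that are unramified in $L(\mu_\nu)$, have Frobenius $\tau_r$, and satisfy $K_{\mathfrak l}=\Q_\ell$. We may assume that all the rational primes $\ell$ obtained are distinct and prime to $\nu$. They split in $k$, since $\tau_r$ fixes $L^H$.

There is a surjection $\varphi_\ell:G_{\Q_\ell}\to O_r$. In the first case this holds because $\ell\equiv t\pmod n$. In the second case $\ell\equiv1\pmod{|O_r|}$, and we take $\varphi_\ell$ totally ramified. Theorem \ref{Neu.thm} gives an $R$-extension $L'/\Q$ with $L'^{\,O}=k$ which induces these $\varphi_\ell$.

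The group $\Gal(LL'/K)$ embeds in $\overline G\times_CR\cong G$. At each chosen $\mathfrak l$, the local degree of $LL'/K$ is divisible by $|H_r||O_r|$. For $r\nmid|O|$, the adequacy of $L/K$ gives two primes whose local degree is divisible by the $r$-part of $|G|$. Hence $|G|$ divides $[LL':K]$. So $LL'/K$ is a $G$-extension, and it is adequate by Schacher's criterion.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{simple.cor}]
Cyclic groups are $\Q$-admissible, and so are $A_7$ and $M_{11}$ \cite{SS,KN}. By \cite{CS}, the remaining Sylow-metacyclic simple groups are the groups $\PSL_2(q)$ with $q\in\{p,p^2\}$ odd. Their order is divisible by $32$ exactly when $q\equiv\pm1\pmod{32}$, so Theorem \ref{PSL.thm} gives the first assertion.

By the classification of finite simple groups, all but $O(x^{1/5})$ of the non-abelian simple groups of order at most $x$ are of the form $\PSL_2(p)$, and the number of the latter has order of magnitude $x^{1/3}/\log x$. The primes $p\not\equiv\pm1\pmod{32}$ have density $7/8$.
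\end{proof}

A group whose $2$-Sylow subgroup is cyclic or isomorphic to $\Z/4\times\Z/2$ has a normal $2$-complement, and so is solvable. Theorem \ref{main.thm} and Sonn's theorem therefore give:

\begin{cor}
Conjecture \ref{main.conj} holds for all groups of order not divisible by $16$, except possibly for non-solvable groups with $2$-Sylow subgroup $Q_8$.
\end{cor}

Restricting the covers of Theorem \ref{cover.thm}(a) to a general line in the base, we obtain from Bertini's theorem:

\begin{cor}
For $q$ as in Theorem \ref{PSL.thm}, the groups $\PSL_2(q)$ and $\PGL_2(q)$ are Galois groups of regular extensions of $\Q(t)$.
\end{cor}

For example, this applies to $\PSL_2(311)$, although $2,3,5,7$ are all squares modulo $311$.

\section{Proof of Theorem \ref{cover.thm}}\label{cover.sec}

Throughout this section $n=N/2\in\{2,4,8\}$ and $\Omega=\overline{\F}_p$. If $\zeta\in\Omega$ is a primitive $N$-th root of unity and $\eta=\zeta+\zeta^{-1}$, then
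\begin{equation}\label{eta.equ}
\F_q=\F_p+\F_p\,\eta,\qquad\text{and }2\pm\eta\text{ are non-squares in }\F_q.
\end{equation}
Indeed, $q\equiv\pm1\pmod N$ gives $\eta\in\F_q$. If $q=p^2$ then $p\not\equiv\pm1\pmod N$, so $\eta\notin\F_p$. Finally, $2\pm\eta=(\xi+\xi^{-1})^2$ for a root of unity $\xi$ of order $2N$, and $q\not\equiv\pm1\pmod{2N}$.

We construct a conic $\mathcal C$ over a rational function field $k$ in Section \ref{conic2.sec}, and a $\Gamma$-cover of $\mathcal C$ in Sections \ref{mono.sec} and \ref{descent.sec}. Parts (b) and (c) are proved in Section \ref{special.sec}, and part (a) in Section \ref{rational.sec}.

\subsection{An elliptic curve and a conic}\label{conic2.sec}

Let $k=\Q(d)$ if $n\le4$. If $n=8$, let $k=\Q(u)$ and $d=(2u^2-1)/u^4$, so that $1-d=(u^2-1)^2/u^4$. Consider the elliptic curve
$$A:\quad y^2=x^3+2(1+d)x^2+(1-d)^2x$$
over $k$. Its discriminant is $2^8d(1-d)^4$, and $k(A[2])=k(\sqrt d)$. It is a Weierstrass model of the Edwards curve $x^2+y^2=1+dx^2y^2$ with origin $(0,1)$ (see \cite{BL}). On the Edwards curve the points $(0,-1)$ and $(1,0)$ have orders $2$ and $4$, and for $n=8$ the double of the point $(u,u)$ is $(1,0)$. Let $P\in A(k)$ be the one among these points that has order $n$. In Weierstrass coordinates, $(n/2)P=(0,0)$.

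Put $E=A/\langle P\rangle$, and write $E$ as $y^2=f(x)$ with $f$ a monic cubic. The cover $A\to E$ and an isomorphism $\langle P\rangle\cong\mu_n(\Omega)$ define a $G_k$-invariant character $\psi:\pi_1(E_{\overline k})\to\Omega^\times$ of order $n$. Let
$$\Xi=\{\chi:\pi_1(E_{\overline k})\to\Omega^\times\mid\chi^2=\psi\}.$$
Every $\chi\in\Xi$ has order $N$.

We identify the points of $E[2]$ with their $x$-coordinates $B=\{e_1,e_2,e_3,\infty\}$. Through the Weil pairing we also identify them with the characters of order at most $2$: the point $e_i$ is the character of the double cover given by $\sqrt{x-e_i}$. Thus $\Xi$ is a torsor under $E[2]$. Put $T=\psi^{n/2}\in E[2]$.

Translation by $e\in E[2]$ induces an automorphism $t\mapsto t*e$ of $\PP^1=E/{\pm1}$. Define
$$\mathcal C=(\PP^1\times\Xi)/E[2],\qquad (t,\chi)\sim(t*e,\chi e).$$
This is a $k$-form of $\PP^1$, and each $\chi\in\Xi$ identifies $\mathcal C_{\overline k}$ with $\PP^1$. The image of $B\times\Xi$ consists of four points, which we call the {\it punctures}. They correspond to the elements of $\Xi$ by $(e,\chi)\mapsto\chi e$. Let $\mathcal C^\circ$ be their complement.

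We use two kinds of places of $k$. A {\it cusp of the first kind} is a simple zero of $d$, that is, $d=0$ if $n\le 4$ and $2u^2=1$ if $n=8$. Its residue field lies in $F$, so $k$ embeds in $F((d))$. A {\it cusp of the second kind} is a zero of $1-d$, and has residue field $\Q$.

At both kinds of cusps $E$ is, up to an unramified twist, a Tate curve $\Gm/z^{\Z}$ (see \cite[Chapter V]{Sil}). Its geometric fundamental group then has a basis $a,b$, given by compatible roots of $1$ and of $z$. The point $-1\in\Gm$ is the character $a\mapsto1$, $b\mapsto-1$.

\subsubsection*{Cusps of the first kind}
Here $A$ reduces to $y^2=x(x+1)^2$. Hence over $F((d))$ it is the twist of $\Gm/z_0^{\Z}$, with $\ord z_0=1$, by the character $\varepsilon$ of $F(\sqrt{-1})/F$. As $P$ is rational and $\ord z_0=1$, we have $\langle P\rangle=\mu_n$. So $E$ is the twist of $\Gm/z^{\Z}$ with $z=z_0^n$.

Choose $b$ to be the image of a compatible system of roots of $z_0$. Then $\psi(a)$ has order $n$ and $\psi(b)=1$. If $\kappa$ denotes the Kummer cocycle of $z_0$, then
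$$\sigma(a)=\varepsilon(\sigma)\cyc(\sigma)\,a,\qquad\sigma(b)=\varepsilon(\sigma)\bigl(b+n\kappa(\sigma)a\bigr).$$
On $G_F$ one has $\varepsilon\cdot\cyc\equiv1\pmod N$. Take $\chi\in\Xi$ with $\chi(b)=1$. Since $\chi(a)^n=-1$, we get
\begin{equation}\label{first.equ}
\sigma\chi=\chi\, e^{\kappa(\sigma)},\qquad\text{where $e$ is the point }-1\in\Gm.
\end{equation}
Let $t_0\in\PP^1\setminus B$ be the image of $\sqrt{z_0}\in\Gm$. Since $\sigma\sqrt{z_0}=(-1)^{\kappa(\sigma)}\sqrt{z_0}$, the element $\sigma$ sends $t_0$ to $t_0*e^{\kappa(\sigma)}$. Comparing with (\ref{first.equ}), we see that $(t_0,\chi)$ defines a rational point
\begin{equation}\label{point.equ}
w_0\in\mathcal C^\circ\bigl(F((d))\bigr).
\end{equation}

\subsubsection*{Cusps of the second kind}
Here $A$ reduces to $y^2=x^2(x+4)$. Hence over the completion $A=\Gm/z_0^{\Z}$, with $\ord z_0\in\{4,8\}$. The point $(n/2)P=(0,0)$ reduces to the node, so $\langle P\rangle$ contains no non-trivial root of unity. It is therefore generated by an $n$-th root $z$ of $z_0$, and $E=\Gm/z^{\Z}$. In particular, $\ord z$ is a power of $2$ and $\psi(a)=1$.

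It follows that $\Xi$ contains characters with $\chi(a)=1$ and characters with $\chi(a)=-1$, and that $T$ is the point $-1\in\Gm$. A character which is trivial on $a$ is Galois invariant. Hence
\begin{equation}\label{second.equ}
\text{$\mathcal C$ is split over the completion at a cusp of the second kind.}
\end{equation}

\begin{lem}\label{theta.lem}
The action of $G_k$ on the two-element set $\Xi/\langle T\rangle$ cuts out $k(\sqrt d)$. If $n\ge4$, then $\mathcal C$ has a point over $k(\sqrt d)$.
\end{lem}

\begin{proof}
Restriction to $\pi_1(A_{\overline k})$ embeds $\Xi/\langle T\rangle$ in the group of quadratic characters of $\pi_1(A_{\overline k})$, which is $A[2]$. So the action is trivial over $k(\sqrt d)$. It is non-trivial over $k$ by (\ref{first.equ}), because there $T(a)=-1$ and so $T\neq e$.

The kernel of the dual isogeny $E\to A$ is cyclic of order $n$, Galois stable, and contains $T$. If $n\geq4$, let $\pm Q$ be its points of order $4$. Then $x(Q)$ is $k$-rational, and $x(Q)*T=x(Q)$ since $Q+T=-Q$. So $(x(Q),\chi)\sim(x(Q),\chi T)$, and this point of $\mathcal C$ is rational over $k(\sqrt d)$.
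\end{proof}

\subsection{The local system}\label{mono.sec}

For $t\in\PP^1\setminus B$ consider the genus two curve
$$H_t:\quad y^2=f(v^2+t),$$
which is a ramified double cover of $E$ through $x=v^2+t$. For $\chi\in\Xi$, the spaces $H^1(H_t,\chi)$ form a local system $V_\chi$ of $\Omega$-vector spaces on $\PP^1_{\overline k}\setminus B$. Since $\chi$ remains non-trivial on $H_t$, the rank of $V_\chi$ is $2$. Since $H^1(E,\chi)=0$, the stalk at $t$ is also
$$H^1\bigl(E\setminus x^{-1}(t),\ \chi\otimes\mathcal K(x-t)\bigr),$$
where $\mathcal K(\,\cdot\,)$ denotes the quadratic Kummer local system of a function.

\begin{lem}\label{sym.lem}
For $e\in E[2]$, the pullback of $V_\chi$ by $t\mapsto t*e$ is the tensor product of $V_{\chi e}$ with a local system of rank one.
\end{lem}

\begin{proof}
For $e=e_i$ there is a constant $c_i\neq 0$ such that
$$x*e_i-t*e_i=c_i\,\frac{x-t}{(x-e_i)(t-e_i)}.$$
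Translation preserves $\chi$. So translating both variables by $e_i$ pulls $\chi\otimes\mathcal K(x-t)$ back to $\chi e_i\otimes\mathcal K(x-t)\otimes\mathcal K(t-e_i)$. The last factor depends only on $t$.
\end{proof}

To compute the monodromy, embed $\overline k$ in $\C$. Fix a base point $t$ and arcs from $t$ to $e_1,e_2,e_3$ which meet only at $t$. Let $g_i$ be the monodromy of $V_\chi$ around $e_i$ along the $i$-th arc. The two points of $E$ above $t$ are joined by a path $\alpha_i$ lying over the $i$-th arc. We orient all three paths in the same way and put $c_{ij}=\alpha_i-\alpha_j\in H_1(E,\Z)$. Then $c_{12},c_{23}$ is a basis and $c_{13}=c_{12}+c_{23}$.

\begin{lem}\label{PL.lem}
One has $g_i=1+R_i$ with $R_i^2=0$, and for $i\neq j$,
$$\tr(R_iR_j)=-\bigl(2+\chi(c_{ij})+\chi(c_{ij})^{-1}\bigr).$$
\end{lem}

\begin{proof}
As $t\to e_i$ the curve $H_t$ acquires one node, with local equation $y^2=\text{unit}\cdot(v^2+t-e_i)$. The vanishing cycle $\delta_i$ is the preimage in $H_t$ of the $i$-th arc. The coefficient system comes from $E$, so it is trivial near the node. Thus $\delta_i$ defines a class $\delta_i$ with coefficients in $\chi$ and a class $\delta_i^\vee$ with coefficients in $\chi^{-1}$, by dual trivializations. The Picard--Lefschetz formula reads $R_i(\alpha)=\pm\langle\alpha,\delta_i^\vee\rangle\delta_i$, with a sign independent of $i$. As $\langle\delta_i,\delta_i^\vee\rangle=0$, we get $R_i^2=0$, and
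$$\tr(R_iR_j)=\langle\delta_j,\delta_i^\vee\rangle\langle\delta_i,\delta_j^\vee\rangle.$$

The cycles $\delta_i$ and $\delta_j$ meet exactly at the two points with $v=0$, and we may assume that they do so transversally. The hyperelliptic involution exchanges these points and reverses both cycles, so the two crossings have the same sign. The loop which goes from one crossing to the other along $\delta_i$ and returns along $\delta_j$ maps to $\pm c_{ij}$ in $E$. Hence the two intersection numbers are $\omega(1+\chi(c_{ij}))$ and $-\omega^{-1}(1+\chi(c_{ij})^{-1})$ for some $\omega\in\Omega^\times$. Their product is as stated.
\end{proof}

Choose the embedding so that $E$ is close to a cusp of the second kind. Let $e_1,e_2$ be the points $\pm z^{1/2}$, which collide at the cusp. Then $e_3=T$, and we may choose the arcs so that $c_{12}=\pm a$. Take $\chi\in\Xi$ with $\chi(a)=-1$. Then $\zeta=\chi(c_{23})$ has order $N$, and $\chi(c_{13})=-\zeta$. With $\eta=\zeta+\zeta^{-1}$, Lemma \ref{PL.lem} gives
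$$\tr(R_1R_2)=0,\qquad\tr(R_1R_3)=-(2-\eta),\qquad\tr(R_2R_3)=-(2+\eta).$$
So the $R_i$ are non-zero nilpotent matrices, and $\ker R_1=\ker R_2\ne\ker R_3$. Write $U(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. In a suitable basis,
\begin{equation}\label{matrices.equ}
g_1=U(2-\eta),\qquad g_2=U(2+\eta),\qquad g_3=\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\end{equation}
By (\ref{eta.equ}), $g_1$ and $g_2$ generate $U(\F_q)$. Two distinct $p$-Sylow subgroups generate $\SL_2(q)$, so the monodromy group is $\SL_2(q)$.

There are two classes of non-trivial unipotent elements in $\Gamma_0$, represented by $U(s)$ for $s\in\F_q^\times/\F_q^{\times2}$. By (\ref{eta.equ}), $g_1$ and $g_2$ lie in the non-square class. The matrix $g_3$ is conjugate in $\SL_2(q)$ to $U(1)$, and so is
$$-g_\infty=-(g_1g_2g_3)^{-1}=\begin{pmatrix}-1&4\\-1&3\end{pmatrix}.$$
Since $e_3=T$, we conclude:
\begin{equation}\label{classes.equ}
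\begin{array}{l}
\text{the local monodromies at two punctures are conjugate in $\Gamma_0$}\\
\text{if and only if the punctures have the same image in $\Xi/\langle T\rangle$.}
\end{array}
\end{equation}

\subsection{Descent to $\Q$}\label{descent.sec}

Each $\chi\in\Xi$ identifies $\mathcal C^\circ_{\overline k}$ with $\PP^1\setminus B$. So $V_\chi$ defines a projective representation
$$\overline\rho:\pi_1(\mathcal C^\circ_{\overline k})\to\PGL_2(\Omega).$$
By Lemma \ref{sym.lem}, its conjugacy class does not depend on $\chi$. The family $H_t\to E$ is defined over $k$, so the conjugate of $V_\chi$ by $\sigma\in G_k$ is $V_{\sigma\chi}$. Hence the conjugacy class of $\overline\rho$ is $G_k$-invariant.

The image of $\overline\rho$ is $\Gamma_0$, which has trivial centralizer and normalizer $\Gamma$ in $\PGL_2(\Omega)$. Thus every element of $\pi_1(\mathcal C^\circ)$ acts on $\overline\rho$ as conjugation by a unique element of $\Gamma$. This extends $\overline\rho$ to a continuous homomorphism
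$$\rho:\pi_1(\mathcal C^\circ)\to\Gamma.$$
Modulo $\Gamma_0$ it induces a quadratic character of $G_k$. Put $c=(-1)^{(p-1)/2}p$ if $q=p$, and $c=1$ if $q=p^2$.

\begin{lem}\label{det.lem}
The character $\rho\bmod\Gamma_0$ cuts out $k(\sqrt{cd})$.
\end{lem}

\begin{proof}
For a puncture $w$, let $\cl(w)\in\F_q^\times/\F_q^{\times2}$ be the class of the local monodromy at $w$. Let $\tilde\sigma\in\pi_1(\mathcal C^\circ)$ lie over $\sigma\in G_k$. It conjugates the standard inertia generator at $w$ to the $\cyc(\sigma)$-th power of a standard inertia generator at $\sigma w$. Conjugation by an element of $\Gamma$ multiplies the class of a unipotent element by its determinant. Hence, modulo squares of $\F_q$,
$$\det\rho(\tilde\sigma)=\cyc(\sigma)\cdot\cl(\sigma w)/\cl(w).$$
The first factor on the right is the character of $\Q(\sqrt c)$. By (\ref{classes.equ}) and Lemma \ref{theta.lem}, the second is the character of $k(\sqrt d)$.
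\end{proof}

Let $\widetilde{\mathcal C}\to\mathcal C^\circ$ be the $\Gamma$-torsor defined by $\rho$. Since $k(\sqrt{cd})$ is not a constant extension of $k$, the homomorphism $\rho$ remains surjective over $\overline\Q k$. So the function field of $\widetilde{\mathcal C}$ is regular over $\Q$, of transcendence degree $2$. Let $X$ be a smooth projective model of this field on which $\Gamma$ acts. Then
\begin{equation}\label{quotients.equ}
\Q(X)^\Gamma=k(\mathcal C),\qquad\Q(X)^{\Gamma_0}=k(\sqrt{cd})(\mathcal C).
\end{equation}
Since $\widetilde{\mathcal C}$ is regular of dimension one and $X$ is proper, the rational map $\widetilde{\mathcal C}\dashrightarrow X$ is an equivariant morphism.

\subsection{The special points}\label{special.sec}

We work over $\C$ near a cusp of either kind. Let $m=\ord z$. Thus $m=n$ for the first kind, and $m$ is a power of $2$ for the second. Pass to a double cover of a small punctured disc around the cusp, with a coordinate $s$ such that $z=s^{2m}$. For the first kind we take $s=\sqrt{z_0}$.

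Let $\chi$ be the character chosen above: it is that of (\ref{first.equ}) for the first kind, and that of (\ref{matrices.equ}) for the second. A loop around $s=0$ fixes $a$ and sends $b$ to $b\pm2ma$. It therefore fixes $E[2]$, and it fixes $\chi$ since $\chi(a)^{2m}=1$. So over the punctured disc $\chi$ identifies $\mathcal C^\circ$ with the set of pairs $(s,t)$, $t\notin B$.

On the Tate curve, the $x$-coordinate of $w\in\Gm$ is
$$\sum_{j\in\Z}\frac{z^jw}{(1-z^jw)^2}$$
up to an affine transformation. Let $e_1,e_2,e_3$ be the points $s^m,-s^m,-1$. After an affine change of the coordinate $t$, meromorphic in $s$, we have
$$e_1=0,\qquad e_2=\lambda(s),\qquad e_3=1,\qquad\text{with }\ord_s\lambda=m.$$
For the first kind, the same formula shows that the point $t_0$, which comes from $w=s$, has $\ord_st_0=1$.

Consider the two regions
$$W_0=\{|t|>|\lambda(s)|,\ t\ne1\},\qquad W_1=\{|t|<1,\ t\ne0,\lambda(s)\}.$$
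Each is topologically the product of the punctured disc with a fiber. Take a base point in $W_0\cap W_1$. Let $\gamma$ be the loop on which $s$ is fixed and $t$ circles the origin. Let $\gamma_0$ and $\gamma_1$ be the loops on which $s$ circles the origin, with $t$ fixed for $\gamma_0$ and $t/\lambda(s)$ fixed for $\gamma_1$. These three loops commute, $\gamma_i$ is central in $\pi_1(W_i)$, and
\begin{equation}\label{loops.equ}
\gamma_1=\gamma_0\gamma^m.
\end{equation}
Choose the arcs to $e_1,e_2$ inside $W_1$ and the arc to $e_3$ inside $W_0$. Then $c_{12}=\pm a$, and with a suitable choice of the arcs $\rho(\gamma)=g_1g_2$. Moreover,
\begin{equation}\label{central.equ}
\rho(\gamma_1)\text{ centralizes }g_1\text{ and }g_2,\qquad\rho(\gamma_0)\text{ centralizes }g_1g_2\text{ and }g_3.
\end{equation}
We shall use that two non-commuting unipotent elements have trivial common centralizer in $\PGL_2(\Omega)$.

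\begin{proof}[Proof of Theorem \ref{cover.thm}(b)]
Take a cusp of the first kind. Then $\xi=\chi(a)$ has order $N$. By Lemma \ref{PL.lem}, $\tr(R_1R_2)\ne0$, so $g_1$ and $g_2$ do not commute. By (\ref{central.equ}), $\rho(\gamma_1)=1$. The same lemma gives $\tr(g_1g_2)=-(\xi+\xi^{-1})$. So $g_1g_2$ has eigenvalues $-\xi^{\pm1}$, and $\rho(\gamma)$ has order $n$.

As $s$ circles the origin once, the point $(s,t_0)$ stays in $W_0\cap W_1$ and describes the loop $\gamma_0\gamma=\gamma_1\gamma^{1-n}$. Its image under $\rho$ is $\rho(\gamma)$, of order $n$.

The point $w_0$ of (\ref{point.equ}) gives a homomorphism $\Phi:G_{F((d))}\to\Gamma$ and a point $\tilde w_0$ of $\widetilde{\mathcal C}$ over the algebraic closure of $F((d))$, with $\sigma(\tilde w_0)=\tilde w_0\Phi(\sigma)$. Write $G_{F((d))}=\widehat\Z(1)\rtimes G_F$. Let $g$ be the image under $\Phi$ of a generator of $\widehat\Z(1)$, and let $h$ be the restriction of $\Phi$ to $G_F$. Then $h(\sigma)gh(\sigma)^{-1}=g^{\cyc(\sigma)}$. One turn of $s$ is two turns of $d$, so the computation above shows that $g^2$ has order $n$. Since $n$ is even, $g$ has order $2n=N$.

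Finally, since $X$ is proper, the image of $\tilde w_0$ in $X$ specializes at $d=0$ to a point $x_0\in X(\overline\Q)$. Specialization is Galois equivariant and $\widehat\Z(1)$ acts trivially on $\overline\Q$. Hence $x_0g=x_0$ and $\sigma(x_0)=x_0h(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover.thm}(c)]
Take a cusp of the second kind, so that (\ref{matrices.equ}) holds. The elements $g_1g_2=U(4)$ and $g_3$ do not commute, so $\rho(\gamma_0)=1$ by (\ref{central.equ}). By (\ref{loops.equ}), $\rho(\gamma_1)=U(4m)$.

Put $t'=t/\lambda(s)$. For small $\epsilon$, the set $0<|s|,|t'|<\epsilon$ lies in $W_1$. Its fundamental group is generated by $\gamma_1$ and a loop around $e_1$. The image of this group under $\rho$ is generated by $U(4m)$ and $U(2-\eta)$. By (\ref{eta.equ}) it equals $U(\F_q)$, which is a $p$-Sylow subgroup of $\Gamma$.

The elements of $k(\mathcal C)$ are meromorphic in $(s,t')$ at the origin. We thus obtain an embedding of $k(\mathcal C)$ in $\C((s))((t'))$ such that the absolute Galois group of the latter field has image $U(\F_q)$ in $\Gamma$. Lift this point to $X$ over the algebraic closure, and specialize first $t'$ and then $s$ to $0$, using the properness of $X$. As in the previous proof, the resulting point of $X(\C)$ is fixed by $U(\F_q)$. The fixed locus of $U(\F_q)$ is defined over $\Q$, so it has a point over $\overline\Q$.
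\end{proof}

\subsection{Rationality}\label{rational.sec}

Let $\beta\in\Br(k)$ be the class of the conic $\mathcal C$.

\begin{lem}\label{beta.lem}
Either $\beta=0$, or $n=4$ and $\beta=(2,d)$, or $n=8$ and $\beta=(2u^2-1,\,1+u)$.
\end{lem}

\begin{proof}
At a place where $A$ has good reduction, so does $E$, and $\Xi$ is unramified. There $\mathcal C$ extends to a smooth conic, so $\beta$ has trivial residue. By (\ref{second.equ}), $\beta$ vanishes over the completion at a cusp of the second kind. So do the two symbols in the statement, since their entries $d$ and $2u^2-1$ are squares there.

By (\ref{point.equ}), the residue of $\beta$ at the cusp of the first kind becomes a square in $F$. For $n=2$ it is therefore trivial. For $n=4$ it is $1$ or $2$. For $n=8$ the residue field is $\Q(\sqrt2)$, and the residue is $1$ or $2+\sqrt2$. In the last two cases the non-trivial value is the residue of the stated symbol, because $1+1/\sqrt2=(2+\sqrt2)/2$.

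Let $\beta'$ be $\beta$ if this residue is trivial, and the sum of $\beta$ and the stated symbol otherwise. It suffices to show that $\beta'=0$.

If $n\le4$, then $\beta'$ can have a non-trivial residue only at $d=\infty$, and (B1) excludes this. If $n=8$, it can have non-trivial residues only at $u=0$ and $u=\infty$. By Lemma \ref{theta.lem}, $\beta'$ is split by $k(\sqrt d)=k(\sqrt{2u^2-1})$. So its residue at $0$ is $1$ or $-1$, and its residue at $\infty$ is $1$ or $2$. By (B1) their product is a square, so both are trivial.

In all cases $\beta'\in\Br(\Q)$. It vanishes over the completion at a cusp of the second kind, which is a Laurent series field over $\Q$. Hence $\beta'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover.thm}(a)]
We use (\ref{quotients.equ}). If $n\ge4$, then either $c=1$, or $c=\pm p\equiv1\pmod 8$. In both cases the quaternion algebras $(2,c)$ and $(2,-c)$ are split over $\Q$.

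The field $k(\sqrt{cd})$ is rational over $\Q$. This is clear for $n\le4$. For $n=8$ it is the function field of the conic $2u^2-cv^2=1$, which has a rational point since $(2,-c)$ is split. This settles the case $\beta=0$.

Suppose that $n=4$ and $\beta=(2,d)$. Then $X/\Gamma$ is birational to the surface $x^2-2y^2=d$, which is rational. Over $k(\sqrt{cd})$ the class $\beta$ becomes $(2,c)=0$, so $X/\Gamma_0$ is rational as well.

Suppose that $n=8$ and $\beta=(2u^2-1,1+u)$. Then $X/\Gamma$ is birational to
$$x^2-(2u^2-1)y^2=1+u.$$
The non-trivial residues lie at $2u^2=1$ and $u=\infty$, of total degree $3$. The surface has the smooth rational point $(u,x,y)=(0,1,0)$, so it is rational by (B2).

The surface $X/\Gamma_0$ is birational to
\begin{equation}\label{surface.equ}
2u^2-cv^2=1,\qquad x^2-cy^2=1+u.
\end{equation}
This is a conic bundle with class $(c,1+u)$ over the rational curve given by the first equation. If $c=1$ it is rational. Assume that $c=\pm p$, so that $p\equiv\pm1\pmod{16}$. At the zeros of $1+u$ one has $cv^2=1$, so the residue there is trivial. Non-trivial residues can thus occur only at the poles of $u$, which have total degree $2$. By (B2), it remains to find a solution of (\ref{surface.equ}) with $u\ne-1$ in every completion of $\Q$.

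\begin{itemize}
\item If $c$ is a square in the completion, take $u=1$. This includes $\Q_2$, since $c\equiv1\pmod8$.
\item In $\mathbb R$ and in $\Q_p$, both $2$ and $2+\sqrt2$ are squares. Take $u=1/\sqrt2$ and $v=y=0$.
\item Let $\ell\neq2,p$ be a prime such that $c$ is not a square modulo $\ell$. The smooth affine conic $2u^2-cv^2=1$ has at least $\ell-1$ points over $\F_\ell$, and none of them has $u=-1$. Lift one of them to $\Z_\ell$. Then $1+u$ is a unit, hence a norm from the unramified extension $\Q_\ell(\sqrt c)$.
\end{itemize}
Thus $X/\Gamma_0$ is rational, and the proof of Theorem \ref{cover.thm} is complete.
\end{proof}

\end{document}
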